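\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem*{Main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\MM}{{\mathcal M}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\HHH}{{\mathbf H}}
\newcommand{\GGG}{{\mathbf G}}
\newcommand{\CCC}{{\mathbf C}}
\newcommand{\RRR}{{\mathbf R}}
\newcommand{\QQQ}{{\mathbf Q}}
\newcommand{\ZZZ}{{\mathbf Z}}
\newcommand{\G}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pr}{\partial}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Linear growth of Morse numbers]
{Linear growth of Morse numbers of finite covers without $L^2$-homology}
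\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\MM(M)$ be the least number of critical points of a Morse function on a closed manifold $M$. M.~Gromov asked how this number grows in finite covers. We treat the locally symmetric manifolds covered by $\HHH^{2k+1}\times X_0$, where $X_0$ is any symmetric space of non-compact type with non-zero Euler form. All $L^2$-Betti numbers of these manifolds vanish. We prove that the Morse numbers of their congruence covers nevertheless grow linearly with the degree. In some examples of higher rank this holds for all finite covers.

The bound applies to every CW complex of the given homotopy type. For instance, a subgroup of index $n$ in $SL_2(\ZZZ[\sqrt[3]{2}])$ needs at least $cn$ defining relations. It also follows that the growth rate of Morse numbers depends on the tower of covers, which solves a problem of Pajitnov.
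\end{abstract}
\maketitle

\section*{Introduction and the statement of the result}

The Morse number $\MM(M)$ of a closed manifold $M$ is the least number of critical points that a Morse function on $M$ can have. Counting only the points of index $i$ gives the number $\MM_i(M)$. The following question is due to M.~Gromov (see \cite{Pa}).

\medskip
{\it How does $\MM(M')$ grow when $M'$ runs through finite covers of $M$ of increasing degree?}
\medskip

Morse functions lift, so $\MM(M')\leq\MM(M)\deg M'$, and the first thing to decide is whether the growth is linear. For free abelian $\pi_1(M)$ and $\dim M\geq6$, Pajitnov \cite{Pa} computed the linear term for generic cyclic covers and for certain towers. His answer is homological. So are the usual reasons for linear growth: a non-zero $L^2$-Betti number \cite{Lu}, or linear growth of homology mod $p$ \cite{AOS}.

Consider a closed locally symmetric manifold of non-compact type. If $\chi(M)\neq0$, the growth is linear; see \cite{MTW} for a stronger statement. If $\chi(M)=0$, all $L^2$-Betti numbers vanish \cite{Bo2}. In dimension three, Lackenby \cite{La} used minimal surfaces to prove linear growth for covers with a uniform spectral gap. For hyperbolic manifolds of any dimension, Avramidi and Delzant \cite{AD} gave lower bounds in terms of the injectivity radius, which are at most logarithmic in the degree. In higher rank the known results point the other way. Along towers of regular covers converging to the universal cover, the number of generators is sublinear \cite{FMW}, and so is the number of cells in each dimension below the $\QQQ$-rank \cite{ABFG}. Here we prove a linear lower bound for a class of spaces with $\chi=0$ and of arbitrarily large rank.

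Let $\HHH$ be the real hyperbolic space of dimension $2k+1\geq3$, and let $G_1$ be its group of orientation preserving isometries. Let $X_0=G_0/K_0$ be a symmetric space of non-compact type, or a point. Here $G_0$ is the identity component of the isometry group, and we assume that $G_0$ and $K_0$ have the same absolute rank. Write $\dim X_0=2l$ and put
$$X=\HHH\times X_0,\qquad G=G_1\times G_0,\qquad q=k+l,$$
so that $\dim X=2q+1$. All base points are denoted by $o$.

Let $\G\subset G$ be a lattice. Give $G/\G$ its invariant probability measure, and give $B=\{g\in G_1\mid\dist(go,o)\leq1\}$ the normalized Haar measure. The {\it spectral gap} $\lambda(\G)\in[0,4]$ is the largest number such that
\begin{equation}\label{gap}
\lambda(\G)\,\Big\|f-\int f\Big\|^2\leq\int_B\|gf-f\|^2\,dg
\qquad\text{for all } f\in L^2(G/\G).
\end{equation}

Suppose that $\GGG$ is a simply connected, absolutely almost simple group over a number field $F$, and that $\GGG(F\otimes\RRR)$ maps onto $G$ with compact kernel. The image of a torsion-free congruence subgroup of $\GGG(F)$ will be called a {\it congruence lattice}. Its congruence subgroups define the {\it congruence covers}. Covers are assumed connected.

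\begin{Main}
Let $\G\subset G$ be a torsion-free lattice, and let $M=\G\backslash X$.
\begin{enumerate}
\item There is $c>0$, depending only on $X$, with the following property. For every finite complex $N$ and every $j\geq0$, a CW complex homotopy equivalent to $M\times N$ has at least
$$c\,\lambda(\G)\vol(M)\,b_j(N)$$
cells of dimension $q+j$.

\item Let $\G$ be a congruence lattice. There is $c'>0$ such that for every congruence cover $M'$ of $M$, a CW complex homotopy equivalent to $M'$ has at least $c'\deg M'$ cells of dimension $q$. In particular, if $M$ is closed, then
$$c'\deg M'\leq\MM_q(M')\leq\MM(M')\leq\MM(M)\deg M'.$$
If the congruence kernel of $\GGG$ is finite, the same holds for all finite covers $M'$.
\end{enumerate}
\end{Main}

{\it Remarks:\quad}
1) Let $F$ be a totally real cubic field. Take a quadratic form over $F$ with signatures $(9,1)$, $(8,2)$, $(10,0)$, and let $\GGG$ be its spinor group. This group is anisotropic, and its congruence kernel is finite by Kneser's theorem \cite{Kn}. We obtain a closed locally symmetric $25$-manifold whose $L^2$-Betti numbers vanish and whose Morse numbers grow linearly along {\it every} sequence of finite covers.

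2) The bound is proved for chain complexes over $\CCC\G$. Thus it does not come from torsion in homology either.

3) The lattice need not be cocompact. For $q=2$ we obtain a bound on the number of defining relations. This application and the solution of the problem posed in \cite[\S5.3]{Pa} are in \S5.

4) The factor $b_j(N)$ takes care of reducible examples, such as the product of a congruence hyperbolic $3$-manifold with a surface of large genus. Symmetric spaces such as $SL_3(\RRR)/SO(3)$ and $\HHH^3\times\HHH^3$ are not covered.

\medskip
Here is the plan of the proof. In \S1 we pass to free resolutions. We then cut $\HHH$ into chambers by a periodic family of disjoint hyperplanes, unrelated to $\G$, and put the orbit of $\G$ in random position. For each hyperplane $Y$, the space $Y\times X_0$ has $L^2$-homology in degree $q$. All these homology groups lie in one Hilbert space, where those of the walls of a chamber satisfy a Bessel inequality with constant $2$ (\S2). If there are few $q$-cells, the cycles near the chambers have almost the same von Neumann dimension as the cycles near the walls (\S3). Each wall has two sides, so the Bessel inequality is then almost sharp. This produces an operator-valued function on $G/\G$ which is almost $G_1$-invariant and almost a projection. A change of inner product makes its mean a prescribed scalar between $0$ and $1$, and this contradicts the spectral gap (\S4).

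Several tools come from elsewhere. Cutting along walls is standard in $L^2$-homology, see \cite{DO}, and dimensions over probability spaces are used as in \cite{Ga}. The passage from a spectral gap to an inequality between dimensions goes back to Lubotzky and Zelmanov \cite{LZ}. The change of inner product is an instance of the balancing of Kempf and Ness \cite{KN}; for matrices, the equation in Lemma~\ref{balance} is of the type studied in \cite{Sr}.

\section{Morse numbers of resolutions}

\begin{defi}
Let $D_*$ be a complex of $\CCC\G$-modules. We denote by $\MM_q(D_*)$ the least $r$ for which there are $\CCC\G$-homomorphisms $\alpha:D_q\to(\CCC\G)^r$, $\beta:(\CCC\G)^r\to D_q$ and $\gamma:D_j\to D_{j+1}$, $j=q-1,q$, such that
\begin{equation}\label{homotopy}
\beta\alpha=1+\pr\gamma+\gamma\pr\quad\text{on }D_q.
\end{equation}
If there is no such $r$, we put $\MM_q(D_*)=\infty$.
\end{defi}

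Let $C_*$ be the homogeneous bar resolution of the trivial module $\CCC^m$, so that $C_j$ consists of the finitely supported functions $\G^{j+1}\to\CCC^m$. We write $\MM_q(\G,m)=\MM_q(C_*)$. Recall that $D_*$ {\it dominates} $D'_*$ if there are chain maps $D'_*\to D_*\to D'_*$ whose composition is homotopic to the identity.

\begin{lemm}\label{domin}
1) If $D_*$ dominates $D'_*$, then $\MM_q(D'_*)\leq\MM_q(D_*)$. If $D_q$ is free of rank $r$, then $\MM_q(D_*)\leq r$.

2) A CW complex homotopy equivalent to $M\times N$ has at least $\MM_q(\G,b_j(N))$ cells of dimension $q+j$.

3) If $\G'$ has finite index in $\G$, then $\MM_q(\G',m)\geq\MM_q(\G,m)$.
\end{lemm}

\begin{proof}
For 1), compose $\alpha,\beta,\gamma$ with the two chain maps and add the given homotopy. For 2), the chain complex of $X\times N$ is homotopy equivalent over $\CCC\G$ to the tensor product of a free resolution of $\CCC$ with $H_*(N;\CCC)$. After a shift by $j$ it dominates $C_*$ with $m=b_j(N)$. For 3), the complex induced from the bar resolution of $\G'$ is homotopy equivalent to $\CCC\G\otimes_{\CCC\G'}C_*$. By the transfer, $C_*$ is a direct summand of the latter.
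\end{proof}

The Main Theorem will follow from the next statement, which is proved in \S\S2--4.

\begin{theo}\label{alg}
There is $c=c(X)>0$ such that $\MM_q(\G,m)\geq c\,m\,\lambda(\G)\vol(\G\backslash X)$ for every torsion-free lattice $\G\subset G$ and every $m\geq1$.
\end{theo}

\section{Hyperplanes and harmonic forms}

The group $\G$ plays no role in this section. Let $S$ be the sphere at infinity of $\HHH$; it has dimension $2k$. On $k$-forms on $S$, the $L^2$-norm and the Hodge star are conformally invariant. Hence $G_1$ acts unitarily, by push-forward, on the $L^2$-closure $\EE$ of the smooth exact complex $k$-forms. For an open round ball $D\subset S$, let $\HH(D)$ be the space of closed and coclosed square integrable $k$-forms on $D$.

The boundary of a hyperplane $Y\subset\HHH$ divides $S$ into two balls $D,D'$, which are exchanged by the reflection in $Y$. Let $\EE_Y$ be the space of reflection invariant forms on $S$ whose restriction to $D$ lies in $\HH(D)$.

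Identify $S$ with $\RRR^{2k}\cup\{\infty\}$. Let $Y_0$ be the hyperplane bounded by the unit sphere, and let $H\cong SO_0(2k,1)$ be the stabilizer in $G_1$ of the unit ball. A closed and coclosed form on this ball has harmonic coefficients. Its expansion in homogeneous polynomials gives an orthogonal decomposition $\EE_{Y_0}=\bigoplus_{n\geq0}E_n$. Put $E=E_0$ and $\nu=\dim E=\binom{2k}{k}$, and let $\iota:E\to\EE_{Y_0}$ be the inclusion. Its adjoint $\iota^*$ is evaluation at $0$.

\begin{lemm}\label{bessel}
1) We have $\EE_Y\subset\EE$. Let $p_Y:\EE\to\EE_Y$ be the orthogonal projection. For $\eta\in\EE$, the form $(p_Y\eta)|_D$ is the orthogonal projection of $\eta|_D$ to $\HH(D)$.

2) If hyperplanes $Y_i$ bound pairwise disjoint balls $D_i$, then $\sum_ip_{Y_i}\leq2$.
\end{lemm}

\begin{proof}
1) We may take $Y=Y_0$. A form in $E_n$ is smooth up to $\pr D$ from both sides, and its two pull-backs to $\pr D$ agree. So it is closed as a current. Since $H^k(S)=0$, it lies in $\EE$.

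Let $\xi\in\EE_Y$ and $\xi'=(1_D-1_{D'})\xi$. The reflection reverses the orientation, so $*\xi'\in\EE_Y\subset\EE$. Hence $\xi'$ is orthogonal to $\EE$. This means that $\langle\eta,\xi\rangle=2\langle\eta|_D,\xi|_D\rangle$ for every $\eta\in\EE$. Apply this to $\eta-p_Y\eta$.

2) By 1) we have $\|p_{Y_i}\eta\|^2\leq2\|\eta|_{D_i}\|^2$.
\end{proof}

\begin{lemm}\label{explicit}
1) Let $a\in G_1$ be the dilation of $\RRR^{2k}$ by $e^{-t}$, where $t>0$. Then $a^{-1}p_{aY_0}$ acts on $E_n$ as multiplication by $e^{-(k+n)t}$.

2) For $h\in H$ we have $\iota^*h\iota=\mu(h)v(h)$, where $v(h)$ is unitary and $\mu$ is a positive continuous function.

3) For a suitable Haar measure on $H$, the map $\xi\mapsto(h\mapsto\iota^*h^{-1}\xi)$ is an isometric embedding $\EE_{Y_0}\to L^2(H;E)$.
\end{lemm}

\begin{proof}
By Lemma~\ref{bessel}, the forms $\xi\in E_n$ and $p_{aY_0}\xi$ agree on the ball of radius $e^{-t}$. This gives 1). Point 2) holds because the derivative of $h^{-1}$ at $0$ is conformal. Finally, $\|\iota^*h^{-1}\xi\|$ is a constant multiple of the length of $\xi$ at $h(0)$ in the Poincar\'e metric. So 3) follows from the conformal invariance of the $L^2$-norm.
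\end{proof}

Let $\pi_Y:\HHH\to Y$ be the orthogonal projection. Let $\kappa:Y\to D$ send a point to the end of the normal ray issuing from it; this map is conformal. For $\xi\in\EE_Y$ put
$$\wh\xi=\pi_Y^*\kappa^*\xi.$$
This closed form on $\HHH$ is the pull-back of an $L^2$ harmonic form on $Y$. It does not change if $D$ is replaced by $D'$.

A {\it test form} is a form $\eta=d\omega$, where $\omega$ is a $(k-1)$-form which is smooth on the closed Poincar\'e ball $\HHH\cup S$. The pull-backs $\eta_S$ of test forms to $S$ are dense in $\EE$. Write $|y|=\dist(o,y)$ for $y\in\HHH$. The hyperbolic length of a test form at $y$ is $O(e^{-k|y|})$.

\begin{lemm}\label{test}
For every test form $\eta$ we have $\eta-\wh{p_Y\eta_S}=d\psi$, where $\psi$ is smooth on $\HHH$ and has length $O(e^{-k|y|})$ within any bounded distance of $Y$.
\end{lemm}

\begin{proof}
Take $Y$ to be the equatorial disc. Then $\kappa$ extends to a diffeomorphism $\overline Y\to\overline D$ which is the identity on the boundary. The Hodge--Morrey decomposition on $\overline D$ (\cite[\S2.4]{Sc}) and Lemma~\ref{bessel} give $\eta_S=p_Y\eta_S+d\omega_1$ on $D$, where $\omega_1$ is smooth on $\overline D$ and pulls back to zero on $\pr D$. Hence
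$$\eta|_Y-\kappa^*p_Y\eta_S=d\psi_1,\qquad\psi_1=\omega|_Y-\kappa^*\omega+\kappa^*\omega_1.$$
The form $\psi_1$ is smooth on $\overline Y$ and pulls back to zero on the boundary. So $\psi_1=d\varrho\wedge\psi'+\varrho\psi''$, where $\varrho$ is a defining function of the boundary and $\psi',\psi''$ are smooth on $\overline Y$. The form $\psi_2=\psi_1-d(\varrho\psi')$ has Euclidean length $O(\varrho)$, hence hyperbolic length $O(\varrho^k)=O(e^{-k|y|})$.

Integration along the normal geodesics gives $\eta-\pi_Y^*(\eta|_Y)=d\psi_3$, where $\psi_3$ satisfies the required bound. Put $\psi=\pi_Y^*\psi_2+\psi_3$.
\end{proof}

By Millson \cite{Mi}, there is a torsion-free cocompact lattice $\Lambda\subset G_1$ such that $\Lambda\backslash\HHH$ contains a closed, connected, embedded, two-sided totally geodesic hypersurface. We fix one for each $k$. The lifts of the hypersurface are called {\it walls}, and the closures of the components of their complement are called {\it chambers}. We write $Y<Q$ if $Y$ is a wall of the chamber $Q$. The chambers and the walls are the vertices and the edges of a tree. The walls of one chamber bound disjoint balls in $S$.

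Let $t_0>0$ be the least distance between two walls, and let $a$ be the dilation by $e^{-t_0}$. After conjugating $\Lambda$ we may assume that $Y_0$ and $Y_1=aY_0$ are walls. They belong to a common chamber $Q_0$. The stabilizer of the ordered pair $(Y_0,Y_1)$ in $\Lambda$ fixes their common perpendicular, so it is trivial.

\begin{lemm}\label{sum}
The function $e^{-k|y|}$ is square integrable on the $t$-neighborhood of a chamber $Q$, for every $t$.
\end{lemm}

\begin{proof}
We may measure $|y|$ from an interior point $o$ of $Q$. Since $\Lambda$ is cocompact, the neighborhood is covered by the $t'$-neighborhoods of the walls $Y<Q$, for some $t'$. On $Y$ we have $\cosh|y|=\cosh\dist(o,Y)\cosh\dist(\pi_Yo,y)$, and the volume growth exponent of $Y$ is $2k-1$. So the integral of $e^{-2k|y|}$ over the $t'$-neighborhood of $Y$ is $O(e^{-2k\dist(o,Y)})$. This is comparable to the visual measure of the ball cut off by $Y$, and these balls are disjoint.
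\end{proof}

\section{Cycles near walls and chambers}

Fix a torsion-free cocompact lattice $\Lambda_0\subset G_0$ (see \cite{Bo1}), and put $\Delta=\Lambda\times\Lambda_0$. Let $U$ be the space of $\CCC^m$-valued $L^2$ harmonic $l$-forms on $X_0$. By our assumption on the ranks it is non-zero \cite{Bo2}, so
$$n_0=\dim_{\Lambda_0}U=m\,b^{(2)}_l(\Lambda_0)>0.$$
Put $V_Y=\EE_Y\otimes U$. An operator on one of the two factors is regarded as an operator on the tensor product.

Let $\Omega=G/\G$. By a {\it module} we mean a measurable field of Hilbert spaces over $\Omega$, with a unitary action of $\Delta$ covering its action on $\Omega$, which embeds equivariantly in the constant field $\ell^2(\Delta)\otimes\ell^2$. An {\it operator} is a bounded, measurable, equivariant field of operators. We use the von Neumann trace $\Tr$ and dimension $\dim$ over $L^\infty(\Omega)\rtimes\Delta$ (see \cite{Lu,Ga}), and put $\|A\|_2^2=\Tr A^*A=\Tr AA^*$. For sections over a space with a free proper action of $\Delta$, the trace is obtained by integrating the pointwise trace of the kernel over a fundamental domain and averaging over $\Omega$.

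The dimensions of the kernel and of the closure of the image of an operator add up to the dimension of its source. Subgroups of $\Delta$ have their own traces. If $A$ acts on a direct sum whose summands are permuted by $\Delta$, then unfolding gives
\begin{equation}\label{unfold}
\|A\|_2^2=\sum_{(i,j)\bmod\Delta}\|A_{ji}\|_2^2,
\end{equation}
where the norm of the block $A_{ji}$ is taken with respect to the stabilizer of $(i,j)$.

We may assume that $r=\MM_q(\G,m)$ is finite. Fix $\alpha,\beta,\gamma$ as in \eqref{homotopy}. A point $x\in\Omega$ is a coset $g\G\subset G$, and left translation carries $\pr,\alpha,\beta,\gamma$ from $\G$ to $x$. The basis of $(\CCC\G)^r$ becomes the set $P_x=x\times\{1,\dots,r\}$. The set $xo\subset X$ is congruent to $\G o$, so it has a bounded number of points in each ball of a given radius. Its average density is $1/\vol(M)$. Hence the module $\ell^2(P_x)$ has dimension
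\begin{equation}\label{eps}
\ve=r\,\frac{\vol(\Delta\backslash X)}{\vol(M)}.
\end{equation}

An {\it $\ell^2$-chain} is a square summable function $x^{j+1}\to\CCC^m$ supported on tuples whose images in $X$ have bounded diameter. It is {\it near} a set $A\subset\HHH$ if these tuples lie within bounded distance of $A\times X_0$. There are finitely many $\G$-orbits of tuples of diameter at most a given number. So on the $\ell^2$-chains supported on such tuples the maps $\pr,\alpha,\gamma$ are bounded and move supports a bounded distance. The same is true of $\beta$ on $\ell^2(P_x)$, and \eqref{homotopy} remains valid.

We regard a tuple $\sigma$ as the smooth barycentric simplex in $X$ spanned by its points. The volume and the diameter of this simplex are bounded in terms of the diameter of the tuple. For a $\CCC^m$-valued form $\Theta$ put
$$(z,\Theta)=\sum_\sigma\Big\langle z(\sigma),\int_\sigma\Theta\Big\rangle.$$
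Call $\Theta$ {\it admissible near $A$} if for every $t$ the suprema of $|\Theta|$ on the $t$-balls about the points of $xo$ within distance $t$ of $A\times X_0$ are square summable. Then $(z,\Theta)$ converges absolutely for $z$ near $A$. If $\Psi$ and $d\Psi$ are admissible near $A$, then $(z,d\Psi)=(\pr z,\Psi)$. The mean value inequality for harmonic forms gives two examples.

\begin{enumerate}
\item[(a)] The map $\xi\otimes u\mapsto\wh\xi\wedge u$ sends each $\Theta\in V_Y$ to a closed form $\wh\Theta$, the pull-back of an $L^2$ harmonic form on $Y\times X_0$. It is admissible near $Y$. For each $t$ the sum of squares is $O(\|\Theta\|^2)$, uniformly in $x$ and $Y$.

\item[(b)] Let $A$ be a wall or a chamber, and let $\psi$ be a form on $\HHH$ of length $O(e^{-k|y|})$ within any bounded distance of $A$. By Lemma~\ref{sum}, $\psi\wedge u$ is admissible near $A$ for every $u\in U$.
\end{enumerate}

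Let $\rho>0$. For $p=(g,i)\in P_x$, let $\bar p\in\HHH$ be the first coordinate of $go$. For a hyperplane or a chamber $A$ put
$$L_A=\ell^2\{p\in P_x\mid\dist(\bar p,A)\leq\rho\},\qquad Z_A=\{z\in L_A\mid\pr\beta z=0\}.$$
We usually omit $x$ from the notation. A ball of radius $\rho$ meets a bounded number of walls and chambers, so the modules $\bigoplus_YL_Y$ and $\bigoplus_QL_Q$ have finite dimension. Here and below the sums run over all walls, respectively over all chambers. By (a), the formula
$$\langle b_Yz,\Theta\rangle=(\beta z,\wh\Theta),\qquad\Theta\in V_Y,$$
defines uniformly bounded maps $b_Y:Z_Y\to V_Y$. They are defined for every hyperplane, and they depend $G$-equivariantly on $(Y,x)$.

\begin{prop}\label{count}
$\dim\bigoplus_QZ_Q\leq\dim\bigoplus_YZ_Y+\ve$.
\end{prop}

\begin{proof}
The kernel of the sum map $\bigoplus_QZ_Q\to\ell^2(P_x)$ has codimension at most $\ve$. Let $(z_Q)$ lie in this kernel. Coorient the walls $\Lambda$-invariantly, and let $z_Y$ be the sum of the $z_Q$ over the chambers on the positive side of $Y$. Then $-z_Y$ is the sum over the negative side. So $z_Y$ is supported within distance $\rho$ of both half-spaces, and therefore $z_Y\in Z_Y$.

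The map $(z_Q)\mapsto(z_Y)$ is bounded, since each $p$ occurs in a bounded number of terms. It is injective, since $z_Q=\sum_{Y<Q}\pm z_Y$.
\end{proof}

\begin{prop}\label{relation}
Let $Q$ be a chamber, and let $z_Y\in Z_Y$, $Y<Q$, be a square summable family with $\sum z_Y=0$ in $L_Q$. Then $\sum b_Yz_Y=0$ in $\EE\otimes U$.
\end{prop}

\begin{proof}
The second series converges by Lemma~\ref{bessel}. Let $\eta$ be a test form and let $u\in U$. Since $\beta z_Y$ is a cycle, Lemma~\ref{test} and (b) give
$$\langle b_Yz_Y,\eta_S\otimes u\rangle=(\beta z_Y,\wh{p_Y\eta_S}\wedge u)=(\beta z_Y,\eta\wedge u).$$
By (b) again, the functional $z\mapsto(\beta z,\eta\wedge u)$ is continuous on $L_Q$. So these numbers add up to zero. The vectors $\eta_S\otimes u$ span a dense subspace.
\end{proof}

\begin{prop}\label{onto}
The module $\bigoplus_YV_Y$ has finite dimension. For every $\delta>0$ there is $\rho$ such that the closure of $\bigoplus_Yb_Y(Z_Y)$ has codimension less than $\delta$ in it.
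\end{prop}

\begin{proof}
The group $\Delta$ acts freely and cocompactly on the manifold $\bigsqcup_YY\times X_0$, and $\bigoplus_YV_Y$ is a space of $L^2$ harmonic $q$-forms on it. This gives the first assertion.

Choose an invariant smooth triangulation of this manifold, with an invariant ordering of the vertices of the simplices. Let $\mathcal K$ be the constant module of simplicial $\ell^2$-cycles of degree $q$ with coefficients in $\CCC^m$. Integration defines an operator $I:\mathcal K\to\bigoplus_YV_Y$, by $\langle Iz,\Theta\rangle=(z,\wh\Theta)$. By Dodziuk's theorem \cite{Do}, integration identifies the $L^2$ harmonic forms with the reduced simplicial $\ell^2$-cohomology. Hence $I^*$ is injective and $I$ has dense image.

Let $\mathcal K^t\subset\mathcal K$ consist of the cycles supported on the simplices all of whose vertices lie within distance $t$ of $xo$. A given vertex fails this condition with probability $1-\vol(M_t)/\vol(M)$, where $M_t$ is the $t$-ball about the base point of $M$. So for large $t$ the codimension of $\mathcal K^t$ is less than $\delta$. The same then holds for the closure of $I(\mathcal K^t)$.

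Let $z\in\mathcal K^t$ be supported on $Y\times X_0$. Replace each vertex by a point of $xo$ at distance at most $t$. We obtain an $\ell^2$-cycle $z'$ on $x$. Straightening the simplices and then applying the prism formula gives a homology between $z$ and $z'$ by simplices of bounded size. Hence $(z',\wh\Theta)=(z,\wh\Theta)$ for $\Theta\in V_Y$. If $\rho$ is large enough, independently of $x$, $Y$ and $z$, then $\alpha z'\in L_Y$. By \eqref{homotopy} we have $\beta\alpha z'=z'+\pr\gamma z'$. So $\alpha z'\in Z_Y$ and $b_Y\alpha z'=Iz$.
\end{proof}

\section{Proof of the main theorem}

Fix $\delta>0$ and choose $\rho$ as in Proposition~\ref{onto}. We have no control of $\rho$ or of the norms of $b_Y$, so the estimates must not involve them. From now on $C$ denotes constants which depend only on $k$.

For a chamber $Q$, let $V_Q\subset\EE\otimes U$ be the closed span of the $V_Y$ with $Y<Q$. Given $s>0$, we equip $L_Y$ and $L_Q$ with the equivalent norms
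$$\|z\|_Y^2=\sum_pe^{s\dist(\bar p,Y)}|z(p)|^2,\qquad
\|z\|_Q^2=2\sum_pe^{s\dist(\bar p,Q)}|z(p)|^2.$$
All adjoints and projections below refer to these norms. Let
$$J:\bigoplus_{(Q,Y),\,Y<Q}(L_Y\oplus V_Y)\longrightarrow\bigoplus_Q(L_Q\oplus V_Q)$$
be the sum of the inclusions $J_{QY}:L_Y\oplus V_Y\to L_Q\oplus V_Q$. It is bounded by Lemma~\ref{bessel}, and its polar decomposition shows that $\bigoplus_QV_Q$ is a module. We have
$$J_{QY}^*J_{QY}=w_{QY}\oplus1,\qquad
w_{QY}(p)=2e^{s(\dist(\bar p,Q)-\dist(\bar p,Y))}.$$

\begin{lemm}\label{weights}
1) For every $Y$ and $p$, one of the two chambers adjacent to $Y$ has $w_{QY}(p)=2$.

2) We have $JJ^*\leq2+o(1)$ as $s\to\infty$.
\end{lemm}

\begin{proof}
For 1), take the chamber on the other side of $Y$ from $\bar p$.

On $V_Q$ the operator $JJ^*$ equals $\sum_{Y<Q}p_Y\leq2$. On $L_Q$ it is multiplication by $\sum w_{QY}(p)$, where the sum is over the walls of $Q$ within distance $\rho$ of $\bar p$. The number of terms is bounded in terms of $\rho$, and each is at most $2$. All the walls of $Q$ but one satisfy $\dist(\bar p,Y)\geq\dist(\bar p,Q)+t_0/2$. Indeed, this is clear if $\bar p\in Q$; otherwise every path from $\bar p$ to $Q$ enters through the same wall. So all the terms but one are at most $2e^{-st_0/2}$.
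\end{proof}

Fix $s$ such that $JJ^*\leq2+\delta'$, where $\delta'\leq1$ and $\delta'\dim\bigoplus_QL_Q\leq\delta$.

Let $\mathcal A$ be the algebra of bounded measurable families $A=(A_{Y,x})$ of operators on $V_Y$, defined for all hyperplanes $Y$, such that $A_{gY,gx}=gA_{Y,x}g^{-1}$ for $g\in G$. We abbreviate $A_{Y_0,x}$ to $A_x$. Such a family defines an operator on $\bigoplus_YV_Y$. Denote by $\tau$ the trace associated with the subgroup $\Lambda_0\subset\Delta$; thus $\tau(1_U)=n_0$. By Lemma~\ref{explicit}(3), $\Tr A$ is the integral of $\tau(\iota^*h^{-1}Ah\iota)$ over a fundamental domain of $\Lambda\cap H$ in $H$. The integrand is constant, since $h^{-1}A_xh=A_{h^{-1}x}$. So
\begin{equation}\label{local}
\Tr A=c_0\,\tau(\iota^*A\iota),\qquad c_0=\vol((\Lambda\cap H)\backslash H).
\end{equation}
Define operators on $U$ by
$$\vp(A)_x=(\tr_E\otimes1)(\iota^*A_x\iota),\qquad
\Phi(A)=\frac1\nu\int_\Omega\vp(A)_x\,dx.$$
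Let $\mathcal N\subset\mathcal A$ be the algebra of bounded operators on $U$ which commute with $G_0$. The map $\Phi:\mathcal A\to\mathcal N$ is positive, unital, and a map of $\mathcal N$-bimodules.

\begin{lemm}\label{balance}
Let $K\in\mathcal A$ be positive and invertible, and let $0<\theta<1$. There is a positive invertible $y\in\mathcal N$ such that
$$\Phi\big(1-y^{1/2}(y+K)^{-1}y^{1/2}\big)=\theta.$$
\end{lemm}

\begin{proof}
We need a fixed point of the map $F(y)=(1-\theta)\Phi((y+K)^{-1})^{-1}$. This map preserves the order. Choose positive numbers with $t_1\leq K\leq t_2$, and put $y_i=t_i(1-\theta)/\theta$. Then $F(y_1)\geq y_1$ and $F(y_2)\leq y_2$. So the iterates $F^n(y_1)$ increase and converge strongly to some $y$ between $y_1$ and $y_2$. Inversion is strongly continuous on positive operators bounded above and away from zero. Hence $F(y)=y$ by dominated convergence.
\end{proof}

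Put $K_0=(b_Yb_Y^*)\in\mathcal A$. Its kernel has dimension less than $\delta$. So for small $t>0$ the spectral projection $K_1=1_{[0,t]}(K_0)$ has $\Tr K_1<\delta$. The operator $K=K_0+K_1$ is invertible. Apply Lemma~\ref{balance} with $\theta=1/(2\nu^2)$, and put
$$R=1-y^{1/2}(y+K)^{-1}y^{1/2}.$$
Then $0\leq R\leq1$ and $\Phi(R)=\theta$.

For a $\Lambda_0$-equivariant field $A$ put $|A|^2=\tau(A^*A)$. We write $A\approx A'$ if $|A-A'|^2\leq C(\ve+\delta)$.

\begin{prop}\label{almost}
We have $\Tr(R-R^2)\leq C(\ve+\delta)$, and $p_{Y_1}R_{Y_0}\approx R_{Y_1}p_{Y_1}$ as fields of operators $V_{Y_0}\to V_{Y_1}$.
\end{prop}

\begin{proof}
Let $\Sigma_Y\subset L_Y\oplus V_Y$ be the graph of $T_Y=y^{-1/2}b_Y:Z_Y\to V_Y$. Let $\Sigma_Q\subset L_Q\oplus V_Q$ be the closed span of the $\Sigma_Y$ with $Y<Q$. By Proposition~\ref{relation}, the maps
$$(z_Y)\mapsto\sum z_Y\in Z_Q,\qquad(z_Y)\mapsto\Big(\sum z_Y,\sum T_Yz_Y\Big)\in\Sigma_Q$$
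on $\bigoplus_{Y<Q}Z_Y$ have the same kernel. The second has dense image. With Proposition~\ref{count} this gives
$$\dim\bigoplus_Q\Sigma_Q\leq\dim\bigoplus_QZ_Q\leq\dim\bigoplus_Y\Sigma_Y+\ve.$$

Let $\Pi_Y,\Pi_Q$ be the projections onto $\Sigma_Y,\Sigma_Q$, and put $\Pi=\bigoplus_{(Q,Y)}\Pi_Y$ and $\Pi'=\bigoplus_Q\Pi_Q$. By Lemma~\ref{weights}(1), the sum of $J_{QY}^*J_{QY}$ over the two chambers adjacent to $Y$ is at least $2$. Therefore
$$\|J\Pi\|_2^2\geq2\dim\bigoplus_Y\Sigma_Y,\qquad
\|\Pi'J\|_2^2\leq(2+\delta')\dim\bigoplus_Q\Sigma_Q.$$
Since $\Pi'J\Pi=J\Pi$, we get
$$\|\Pi'J-J\Pi\|_2^2=\|\Pi'J\|_2^2-\|J\Pi\|_2^2\leq2\ve+\delta.$$
Now $[J^*J,\Pi]=J^*(J\Pi-\Pi'J)+(\Pi'J-J\Pi)^*J$ and $\|J\|^2\leq3$. Hence
\begin{equation}\label{comm}
\|[J^*J,\Pi]\|_2^2\leq12(2\ve+\delta).
\end{equation}

Let $O_Y:L_Y\to V_Y$ and $R^0_Y:V_Y\to V_Y$ be the corresponding blocks of $\Pi_Y$. Then
$$R^0=1-(1+TT^*)^{-1}=1-y^{1/2}(y+K_0)^{-1}y^{1/2},\qquad OO^*=R^0-(R^0)^2.$$
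We read off two kinds of blocks of the commutator, using \eqref{unfold}.

In the diagonal block at $(Q,Y)$, the component $L_Y\to V_Y$ is $O_Y(1-w_{QY})$. By Lemma~\ref{weights}(1), the sum of $(1-w_{QY})^2$ over the two chambers is at least $1$. So $\Tr OO^*$ is bounded by \eqref{comm}. In the block from $(Q_0,Y_0)$ to $(Q_0,Y_1)$, the component $V_{Y_0}\to V_{Y_1}$ is $p_{Y_1}R^0_{Y_0}-R^0_{Y_1}p_{Y_1}$. The stabilizer of this block is $\Lambda_0$. This proves both assertions for $R^0$.

Finally, $R-R^0=y^{1/2}(y+K)^{-1}K_1(y+K_0)^{-1}y^{1/2}$ has norm at most $1$, and the closure of its image has dimension less than $\delta$. Passing from $R^0$ to $R$ therefore changes the trace in the first assertion by at most $3\delta$. It changes the commutator with the restriction of $J^*J$ to $\bigoplus_{(Q,Y)}V_Y$ by an operator with $\|\cdot\|_2^2\leq C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
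For a field $A$ and $g\in G_1$ put $A^g_x=A_{gx}$. Since $G_1$ commutes with $\Lambda_0$ and preserves the measure, $|A^g|=|A|$. Write
$$R_x\iota=\iota A_x+A'_x,\qquad A_x=\iota^*R_x\iota,$$
and abbreviate $\vp(R)$ to $\vp$. We first show that $\vp$ is almost invariant.

By Lemma~\ref{explicit}(1), the operator $W=e^{kt_0}a^{-1}p_{Y_1}$ on $\EE_{Y_0}$ is the identity on $E$. It preserves $E^\perp$ and has norm at most $e^{-t_0}$ there. Since $R_{Y_1,x}=aR_{a^{-1}x}a^{-1}$, Proposition~\ref{almost} gives $WR\approx R^{a^{-1}}W$. Compose with $\iota$ and take the components in $E$ and $E^\perp$. We obtain
$$A\approx A^{a^{-1}},\qquad WA'\approx(A')^{a^{-1}}.$$
But $|WA'|\leq e^{-t_0}|A'|$ and $|(A')^{a^{-1}}|=|A'|$. Hence
$$A'\approx0,\qquad\vp^{a^{\pm1}}\approx\vp.$$

For $h\in H$ we have $\iota^*R^hh\iota=\iota^*hR\iota$. By Lemma~\ref{explicit}(2) this reads
$$\mu(h)\big(A^hv(h)-v(h)A\big)=\iota^*hA'-((A')^h)^*h\iota.$$
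So $A^h\approx v(h)Av(h)^{-1}$ and $\vp^h\approx\vp$, uniformly for $h$ in a fixed compact symmetric neighborhood of $1$ in $H$.

This neighborhood and $a^{\pm1}$ form a compact generating set of $G_1$. Indeed, the Lie algebra of $H$ is a maximal subalgebra, and $a$ does not normalize it. By Baire's theorem, some power of this set contains $B$. Hence $\vp^g\approx\vp$ uniformly for $g\in B$.

Let $\chi$ be the orthogonal projection to $U$, restricted to the $L^2$-forms supported on a fundamental domain of $\Lambda_0$. Then $|\vp|$ is the $L^2$-norm of the function $x\mapsto\vp_x\chi$, which takes values in the Hilbert--Schmidt operators. Inequality \eqref{gap} holds for functions with values in any Hilbert space, and the mean of $\vp$ is $\nu\theta$. We may assume that $\lambda=\lambda(\G)>0$, and we obtain
\begin{equation}\label{upper}
\tau(\vp^2)=\nu^2\theta^2n_0+|\vp-\nu\theta|^2\leq\nu^2\theta^2n_0+C(\ve+\delta)/\lambda.
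\end{equation}

On the other hand, $\tau(\iota^*(R-R^2)\iota)=\tau(A)-\tau(A^2)-|A'|^2$ and $\tau(A)=\tau(\vp)=\nu\theta n_0$. By \eqref{local} and Proposition~\ref{almost},
$$\tau(A^2)\geq\nu\theta n_0-C(\ve+\delta).$$
A positive $\nu\times\nu$ block matrix is at most $\nu$ times its diagonal part. So $A\leq\nu(1\otimes\vp)$ and $\tau(A^2)\leq\nu\tau(\vp^2)$. Therefore
\begin{equation}\label{lower}
\tau(\vp^2)\geq\theta n_0-C(\ve+\delta).
\end{equation}

We have $\theta-\nu^2\theta^2=1/(4\nu^2)$ and $\lambda\leq4$. So \eqref{upper} and \eqref{lower} give $\lambda n_0\leq C(\ve+\delta)$. Let $\delta\to0$ and use \eqref{eps}:
$$r\geq\frac{b_l^{(2)}(\Lambda_0)}{C\vol(\Delta\backslash X)}\;m\,\lambda(\G)\vol(M).$$
The first factor depends only on $X$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Point (1) follows from Theorem~\ref{alg} and Lemma~\ref{domin}.

For (2), let $v$ be the place of $F$ at which $\GGG(F_v)$ maps onto $G_1$. By Clozel's theorem \cite{Cl}, $\GGG(F_v)$ has no almost invariant vectors among the square integrable functions of mean zero on $\GGG(\mathbf A_F)/\GGG(F)$. By strong approximation, these include the functions of mean zero on $G/\G'$ for every congruence subgroup $\G'$ of $\G$. Hence $\lambda(\G')$ is bounded below by a positive constant, and (1) applies with $N$ a point. A Morse function gives a CW complex with one $q$-cell for each critical point of index $q$.

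Suppose that the congruence kernel has finite order $n$. Then every subgroup $\G'$ of finite index in $\G$ has index at most $n$ in a congruence subgroup $\G''$. By Lemma~\ref{domin}(3) we have $\MM_q(\G',1)\geq\MM_q(\G'',1)$. So the bound holds for $\G'$ with the constant $c'/n$.
\end{proof}

\section{Further results and problems}

\subsection{Defining relations}

\begin{theo}
Let $\mathcal O$ be the ring of integers of a cubic field with one complex place, for example $\ZZZ[\sqrt[3]{2}]$. There is $c>0$ such that every presentation of a subgroup of index $n$ in $SL_2(\mathcal O)$ has at least $cn$ relations.
\end{theo}

\begin{proof}
Here $X=\HHH^3\times\HHH^2$ and $q=2$. The congruence kernel is trivial by Serre's theorem \cite{Se}. Fix a torsion-free congruence subgroup $\G$, of index $j$. If a subgroup of index $n$ has a presentation with $r$ relations, then its intersection $\G'$ with $\G$ has one with at most $jr$ relations, and $[\G:\G']\geq n/j$. By attaching cells of dimension at least $3$ to the presentation complex, we obtain a complex homotopy equivalent to $\G'\backslash X$. So $jr\geq c'n/j$.
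\end{proof}

The Reidemeister--Schreier presentation is thus optimal up to a constant in its number of relations. In contrast, the number of generators is $o(n)$ along any tower of normal subgroups with trivial intersection \cite{FMW}.

\subsection{Dependence on the tower}

A {\it nested tower} is a decreasing sequence of subgroups of finite index in the fundamental group, with trivial intersection. For the corresponding covers $M_i$, the ratios $\MM(M_i)/\deg M_i$ decrease to a limit $\mu$. Pajitnov \cite[\S5.3]{Pa} asked whether $\mu$ is independent of the nested tower, at least in dimension $\geq6$. The answer is negative in each of these dimensions, and also for some locally symmetric manifolds of higher rank.

\begin{prop}
Let $M$ be a closed congruence hyperbolic $3$-manifold. Let $N$ be a closed simply connected manifold, or a product of closed hyperbolic surfaces. Then $\pi_1(M\times N)$ has two nested towers of normal subgroups, one with $\mu>0$ and one with $\mu=0$.
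\end{prop}

\begin{proof}
Fix a nested tower of regular covers $N_i$ of $N$; it is constant in the simply connected case. In both cases $\sum_jb_j(N_i)\geq\deg N_i$. Let $M_i$ be a nested tower of regular congruence covers of $M$. Their spectral gaps are bounded below, so point (1) of the Main Theorem gives $\mu>0$ for $M_i\times N_i$.

Since $\MM(M'\times N_i)\leq\MM(M')\MM(N_i)$, it remains to find a nested tower of regular covers $M'_i$ of $M$ with $\mu=0$. Suppose that $M'_{i-1}$ is chosen. By Agol's theorem \cite{Ag}, some regular cover $M''$ of $M$ covers both $M'_{i-1}$ and $M_i$ and fibers over the circle with connected fiber. The $n$-fold cyclic covers of this fibration have Morse numbers bounded independently of $n$. Let $M'_i$ correspond to the kernel of $\pi_1(M'')\to H_1(M'';\ZZZ/n)$. It is regular over $M$ and covers the $n$-fold cyclic cover. So $\MM(M'_i)/\deg M'_i<1/i$ for large $n$.
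\end{proof}

\subsection{Stable Morse numbers and maps of non-zero degree}

Let $M$ and $N$ be closed manifolds. By Lemma~\ref{domin}(1), our bound holds for every free $\CCC\G$-complex which dominates the chain complex of $X\times N$. One example is the Morse complex of a function on $M\times N\times\RRR^n$ which equals a non-degenerate quadratic form outside a compact set, shifted by the index of the form. Hence the stable Morse numbers satisfy the same lower bound.

Another example is the Morse complex of a closed oriented manifold $L$ with a map of non-zero degree to $M\times N$, where $N$ is oriented. Indeed, Poincar\'e duality gives a chain map in the opposite direction, and the composition is homotopic to multiplication by the degree. So
$$\MM_{q+j}(L)\geq c\,\lambda(\G)\vol(M)\,b_j(N).$$

\subsection{Other symmetric spaces}

The proof needs a tree of convex walls whose $L^2$-homology does not vanish. For groups with property (T) there is no such tree. In $\HHH^3\times\HHH^3$ there are walls, but they are $L^2$-acyclic.

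\medskip
{\bf Problem.} Do the Morse numbers of congruence covers grow linearly for every closed arithmetic locally symmetric manifold of non-compact type? The simplest cases not covered here are $SL_3(\RRR)/SO(3)$ and $\HHH^3\times\HHH^3$.

\end{document}
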